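# THE SCALING LIMIT OF INVASION PERCOLATION WITH TRAPPING IN TWO DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We consider invasion percolation with trapping on the triangular lattice, in which regions enclosed by the invader are never invaded. We prove that this growth process has a scaling limit, with time measured by the number of invaded sites. The limit is a measurable function of the near-critical percolation ensemble. It is self-similar and invariant under rotations. The proof first determines which macroscopic clusters the invasion enters, and in what order. It then establishes a law of large numbers for the sites that escape trapping at all smaller scales.

## 1. Introduction

Invasion percolation was devised to describe the slow displacement of one fluid by another in a porous medium [4, 20]. When the displaced fluid is incompressible, a pocket that has been cut off from the outside can no longer be invaded. This *trapping rule* is part of the original model, although the mathematical literature has mostly omitted it. In the plane it has a visible effect: simulations give a fractal dimension close to $1.825$ [18], against $91/48\approx1.896$ without trapping. Here we settle, on the triangular lattice, the question of whether the model with trapping has a scaling limit.

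### 1.1. The model

Give the sites of the triangular lattice $\mathbb T$ independent labels $\tau_v$, uniform on $[0,1]$. *Ordinary invasion* starts from the origin and at each step *takes* the lowest site adjacent to those already taken.

For *invasion with trapping*, put $v_0=0$ and $A_k=\{v_0,\dots,v_k\}$. Let $v_{k+1}$ be the lowest site that is adjacent to $A_k$ and lies in the infinite component of $\mathbb T\setminus A_k$. Write $A=\bigcup_kA_k$.

The links between ordinary invasion and critical percolation were developed in [5, 11, 6]. Following a program proposed in [3], Garban, Pete and Schramm constructed the scaling limits of the near-critical ensemble [9] and of the ordinary invasion tree [10]. The latter is the closest earlier result. It concerns an embedded tree, without trapping and without a time parameter. To our knowledge, no scaling limit was known for the model with trapping.

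Trapping raises two difficulties. Whether a region is trapped depends on the order of invasion and on microscopic contacts between branches. Moreover, the number of untrapped sites is governed by an event involving all near-critical levels at once, which is not an arm event of any one percolation configuration.

Our law of large numbers follows the scheme used for pivotal and cluster measures in [8, 2]. The bootstrap in Section 4 and the coupling in Section 5 go back to Kesten [13, 12].

### 1.2. Notation

Distances are in the maximum norm. We write $B(x,r)$ for a box, $\mathrm{Ann}(x;r,R)=B(x,R)\setminus B(x,r)$, and omit $x$ when $x=0$. The set of sites outside $U$ and adjacent to it is $\partial U$.

A site is *$p$-open* if $\tau_v\le p$ and *$p$-closed* otherwise. A *$p$-cluster* is a component of $p$-open sites. For $p<1/2$, a *$p$-hull* is a $p$-cluster together with the sites it surrounds. A *$p$-island* is a $p$-hull contained in no other. The complement of the islands is the *sea*.

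The *entrance* of an island $H\not\ni0$ is the first site of $\partial H$ taken by ordinary invasion. We call $H$ *entered* if it has an entrance $y$ and no circuit of sites taken up to and including $y$ surrounds $H$.

An *inversion* around a set is a pair $(\alpha,\gamma)$ of circuits surrounding it, with $\gamma$ surrounding $\alpha$ and
$$\min_\alpha\tau>\max_\gamma\tau.$$
For a single site $x$ we also allow $\alpha=\{x\}$.

Let $F(x;m,n)$ be the event that $\mathrm{Ann}(x;m,n)$ contains neither an inversion nor a $1/2$-closed circuit around $x$. For $m=0$ we use the whole box and count $\{x\}$ as a circuit. Put
$$\pi(m,n)=\mathbb P(F(m,n)),\qquad \pi(n)=\pi(0,n),\qquad b_n=n^2\pi(n),$$
with $\pi(m,n)=1$ if $n<m$.

A site $x$ is *exposed* in a $p$-hull $H$ if, for every $q\le p$, each $q$-open circuit in $H$ surrounding $x$ belongs to the $q$-cluster of $x$. A $p'$-hull $H'\subset H$ is exposed in $H$ if, for every $q\in[p',p]$, each $q$-open circuit in $H$ surrounding $H'$ is $q$-connected to $H'$.

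Constants $c,C$ are positive and finite and may change from line to line.

### 1.3. Main results

Let $p_n(\lambda)$ be the near-critical parametrization of [9]. For fixed $\lambda$ and large $n$, it satisfies $p_n(\lambda)-1/2\asymp\lambda n^{-3/4}$. Let $\omega_n(\lambda)$ be the $p_n(\lambda)$-open configuration, scaled by $1/n$. By [9], $\omega_n$ converges in law to the near-critical ensemble $\omega$.

Fix any sequence of real numbers $n\to\infty$, and couple the labels so that this convergence is almost sure. Fix a countable dense set $\Lambda\subset\mathbb R$ of almost sure continuity points of $\omega$.

#### 1.3.1. The scaling limit

**Theorem 1.1.** *There are deterministic numbers $a_n\asymp b_n$ such that*
$$X^n_t=n^{-1}A_{\lfloor a_nt\rfloor},\qquad \mu^n_t=a_n^{-1}\sum_{k\le a_nt}\delta_{v_k/n}$$
*converge in probability to a process $(X_t,\mu_t)$ that is a measurable function of $\omega$. The measures converge weakly, locally uniformly in $t$. The sets converge in the Hausdorff metric for each $t>0$. The measure $\mu_t$ has mass $t$ and no atoms.*

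**Theorem 1.2.** *The law of the limit is invariant under rotations. There is $D\in[7/4,91/48]$ such that, for all $r>0$, we have $a_{rn}/a_n\to r^D$ and $(X_{r^Dt})_t$ has the law of $(rX_t)_t$.*

**Remark 1.** We do not compute $D$, and we do not claim that $t\mapsto X_t$ is continuous.

#### 1.3.2. The entered islands

**Theorem 1.3.** *Let $\lambda\in\Lambda$ be negative, and let $\delta,M>0$ lie outside a countable set. List, in order of entry, the entered $p_n(\lambda)$-islands that meet $B(Mn)$ and have diameter at least $\delta n$. The length of this list, the rescaled clusters and the rescaled areas converge in probability to functions of $\omega$. So do the inclusions between lists at two levels.*

#### 1.3.3. The number of invaded sites

**Theorem 1.4.** *For $m\le n$, we have $\pi(m)\pi(m,n)\asymp\pi(n)$. If $\sigma_n=\min\{k:v_k\notin B(n)\}$, then $\sigma_n/b_n$ and its reciprocal are tight.*

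### 1.4. Structure of the paper

Section 2 collects estimates and deterministic facts. Theorem 1.3 is proved in Section 3 and Theorem 1.4 in Section 4. Theorems 1.1 and 1.2 are deduced in Section 5.

## 2. Correlation length and preliminary results

### 2.1. Correlation length

Put $\ell(p)=|p-1/2|^{-4/3}$. By Kesten's relation [13, 16] and item 1 below, this is the correlation length up to constants.

Given a window $(p,p']$, call a site *gray* if its label lies in the window. *Mixed arms* are disjoint arms, each either $p'$-open or $p$-closed. A site is *$r$-important* if it has four alternating mixed arms to distance $r$.

We use the following known results.

1. ([7]; see [16] for five arms.) At $p=1/2$, the probability of $j$ arms of both colors across $\mathrm{Ann}(m,n)$ is of order $(m/n)^{(j^2-1)/12}$. We need the exponents $1/4$, $5/4$ and $2$.
2. ([14, 19, 1].) The one-arm exponent is $5/48$ in the plane and $1/3$ in the half-plane. The exponent for two disjoint open arms exceeds $1/4$.
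3. ([13, 16].) Up to scale $C\ell(p)$, the Russo–Seymour–Welsh (RSW) estimates and these exponents remain valid. For $p<1/2$, a box of side $n$ meets a $p$-cluster of diameter at least $n/10$ with probability at most $Ce^{-cn/\ell(p)}$. The symmetric statement holds for $p>1/2$.
4. ([6, Lemma 6.3] for four arms on $\mathbb Z^2$; [10, Section 1.3] in the form used here.) If $n\le C\min(\ell(p),\ell(p'))$, then $j$ mixed arms of both types cross $\mathrm{Ann}(m,n)$ with probability at most a constant times the critical probability.
5. ([9].) The convergence $\omega_n\to\omega$ is in the Skorokhod topology over the quad-crossing space of [17]. In our coupling, almost surely, the following therefore holds for all $\lambda\in\Lambda$. If a quad is crossed in $\omega_n(\lambda)$ for infinitely many $n$, then each strictly easier quad is crossed for all large $n$.

For $p>1/2$, item 3 gives a $p$-open circuit in $\mathrm{Ann}(n/2,n)$ joined to infinity, with high probability. Hence
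$$\mathbb P\big(\text{a $p$-closed site outside $B(n)$ is taken}\big)\le Ce^{-cn/\ell(p)}.\tag{1}$$

### 2.2. Gray sites

We use two standard planar facts.

**(P)** Let $U,W$ be disjoint, nonadjacent connected sets of diameter at least $4r$, both adjacent to $z$, with $U$ finite. Then $\partial U$ contains two disjoint arms from $z$ to distance $r$, which alternate with arms in $U$ and $W$.

**(S)** Suppose that a $p'$-open path joins two sites. Choose an inclusion-minimal set $S$ of its gray sites that still joins them when added to the $p$-open sites. Removing $z\in S$ separates the two ends. By (P), $z$ is important up to a quarter of the smaller of the diameters of their components.

Call $z$ an *$s$-fork* if it has five disjoint arms to distance $s$, of which two are higher than $z$ and two are lower.

**Lemma 2.1.** *Fix $r,M$ and a window with $n\le C\min(\ell(p),\ell(p'))$.*

(a) *The expected number of $rn$-important gray sites in $B(Mn)$ is bounded. The probability that two of them are within distance $\rho n$, or have labels within $\rho n^{-3/4}$, tends to $0$ with $\rho$, uniformly in $n$.*

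(b) *The probability that a gray site in $B(Mn)$ has five mixed arms of both types to distance $rn$ is $O(n^{-3/4})$.*

(c) *If $p'\ge1/2$ and $s\le Cn$, the probability that $B(Ms)$ contains a $p'$-open $s$-fork with a $p'$-open fifth arm is $O(s^{-3/4})$.*

*Proof.* A site is gray with probability $O(n^{-3/4})$, independently of its arms. This gives (b) and the first claim of (a). Two sites at distance $d$ are both gray and important with probability at most $Cn^{-3/2}d^{-5/2}(d/n)^{5/4}$. The sum over pairs with $d\le\rho n$ is $O(\rho^{3/4})$. The sum over all pairs is bounded, and requiring close labels contributes a factor $O(\rho)$.

For (c), part (b) covers labels above $1/2-s^{-3/4}$. Lower labels with $\ell(\tau_z)\asymp l\le s$ contribute at most $Cs^2l^{-3/4}l^{-2}e^{-cs/l}$, by items 3 and 4. Sum over dyadic $l$. ∎

**Lemma 2.2.** *Let $q=1/2-\varepsilon$ and $s=\ell(q)$. Fix $\eta>0$ and a rectangle with sides of order $s$, each of length at least $10$. For $J$ large, independently of $s$, with probability at least $1-\eta$ it has a lengthwise crossing that is $q$-open except for at most $J$ sites, all with labels at most $1/2+J\varepsilon$. The same holds for circuits in $\mathrm{Ann}(s,2s)$. It also holds for $q$-closed crossings, with exceptional labels at least $1/2-J\varepsilon$.*

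*Proof.* For bounded $s$ this is trivial. Otherwise, lengthen the rectangle at both ends. For large $J_0$, its middle strip has a $(1/2+J_0\varepsilon)$-open crossing with probability at least $1-\eta/2$. Choose a minimal set of gray sites on this crossing that, together with the $q$-open sites, crosses the lengthened rectangle. Those in the original rectangle are pivotal and far from the boundary, so they are $cs$-important. Apply Lemma 2.1(a) and Markov's inequality. Four crossings make a circuit, and the closed case is symmetric. ∎

Given which sites are gray, below the window or above it, the gray labels are independent and uniform. Thus the crossing in Lemma 2.2 is $(q+\varepsilon/2)$-open, respectively $(q-\varepsilon)$-closed, with conditional probability at least
$$\theta=(2J+2)^{-J}.\tag{2}$$

### 2.3. Order and trapping

The *parent* of a site is the first of its neighbors to be taken. Iterating gives its *line* back to $0$. For finite sets, write $U\prec W$ if the highest site of $U\triangle W$ belongs to $W$. Part (c) below is the description of invasion by strongly disordered optimal paths; see [15].

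**Lemma 2.3.**

(a) *The sequence $(v_k)$ consists of those sites of ordinary invasion that are not surrounded by a circuit of earlier sites. The line of a site of $A$ lies in $A$.*

(b) *If $(\alpha,\gamma)$ is an inversion and $0$ is outside $\gamma$, then $\gamma$ is completed before any site on or inside $\alpha$ is taken.*

(c) *The line of a taken site $v$ is $\prec$-minimal among all paths from $0$ to sites not taken before $v$.*

*Proof.* (a) By induction, the complements of the two invaded sets have the same infinite component, and the same sites of this component are adjacent to each set. The parent of a site in this component belonged to it when it was taken.

(b) The invasion reaches $\gamma$ first. Until $\gamma$ is complete, a site lower than all of $\alpha$ is available.

(c) We use induction on time. Cut the competing path at its first site $w$ not taken before $v$. By the induction hypothesis for the parent of $w$, we may replace the path by the line of $w$. Suppose $w\ne v$, and let $z$ be the highest site on the line of $v$ after the two lines separate. When $z$ was taken, a site on the other branch was available. That site is higher than $z$. ∎

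**Lemma 2.4.** *Let $H\not\ni0$ be a $p$-island. Suppose a circuit $\gamma$ surrounding $H$ is completed before the cluster of $H$ is exhausted. Let $z$ be the highest site of $\gamma$. Then at least one of the following holds.*

(a) *The site $z$ is the last site of $\gamma$ to be taken, and its $\tau_z$-cluster surrounds $H$ without meeting it.*

(b) *The site $z$ is an $s$-fork with*
$$s=\tfrac18\min\{|z|,\max(\operatorname{diam}H,\operatorname{dist}(z,H))\}.$$
*Its fifth arm is lower than $z$ or was taken before $z$.*

*Proof.* Since $H$ is an island, $\tau_z>p$. Thus $z$ is taken before $H$ is touched.

If $z$ is the first site of $\gamma$ to be taken, apply (P) to the previously taken set and $\gamma\setminus\{z\}$. This gives (b).

Otherwise, the component of $\gamma\setminus\{z\}$ among sites lower than $z$ is exhausted before $z$. It therefore differs from the corresponding component $U$ of the cluster of $H$. If $U$ is adjacent to $z$, then (P) gives (b). If not, (a) holds. ∎

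Let $K_0$ be the cluster of the $p$-island containing $0$, when there is one. It is exhausted before any site outside that island is taken. We always reroute the circuits in Lemma 2.4 along $K_0$, so that they avoid the sites surrounded by $K_0$. This does not delay their completion.

For a hull $H$ and $y\in\partial H$, run ordinary invasion in $H\cup\{y\}$ from $y$. Let $T(H,y)$ be the set of sites of $H$ not surrounded by a circuit of earlier sites. By Lemma 2.3(b), these sites are exposed in $H$. For the same reason, an entered island inside $H$ is exposed in $H$, provided $0\notin H$.

**Corollary 2.5.** *Let $H'$ be a hull exposed in an entered $p$-island $H$, possibly $H$ itself. Unless Lemma 2.4(b) holds for $H'$, the hull $H'$ is entered, and $A\cap H'=T(H',y)\neq\emptyset$, where $y$ is its entrance.*

*Proof.* Alternative (a) contradicts exposure if $\tau_z\le p$, and contradicts the entry of $H$ if $\tau_z>p$. So no circuit surrounding $H'$ is completed before its cluster is exhausted. Until then, $y$ is the only taken site of $\partial H'$. Hence any completed circuit meeting $H'$ lies in $H'\cup\{y\}$. ∎

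## 3. Proof of Theorem 1.3

In this section distances are divided by $n$, and labels are replaced by the levels $p_n^{-1}(\tau)$. *Macroscopic* means of diameter bounded below.

Call a deterministic sequence of labelings *regular* if $\omega_n(\lambda)$ converges for every $\lambda\in\Lambda$ and the following holds. For all $\lambda<\lambda'$ in $\Lambda$ and all rational $a$ and $r,M>0$, there is $\rho>0$ such that, for large $n$:

- **(R1)** For each $z\in B(M)$ with first coordinate $a$, any two $\lambda$-open crossings of $\mathrm{Ann}(z;\rho,r)$ are joined in $B(z,r)$.
- **(R2)** Every $\lambda$-open path in $B(M)$ of diameter at least $r$ has width at least $\rho$. The $\rho$-neighborhood of the union of these paths has area at most $r$.
- **(R3)** For the window $(\lambda,\lambda']$, the $r$-important gray sites in $B(M)$ are $\rho$-separated in space and in level. No gray site there has five mixed arms of both types to distance $r$.
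- **(R4)** If $\lambda<0$, the $\lambda$-islands meeting $B(M)$ lie in $B(1/\rho)$, and $K_0$ surrounds $B(\rho)$.
- **(R5)** Sites taken outside $B(r)$ have level at most $1/\rho$. A circuit around $B(M)$ is completed before the invasion leaves $B(1/\rho)$.

Each condition has probability arbitrarily close to $1$ for small $\rho$ and large $n$. For (R1), a failure gives four arms at one of $O(1/\rho)$ places, and $5/4>1$. Condition (R3) is Lemma 2.1. The others follow from RSW, item 3 and (1). For the last part of (R5), use a critical open circuit surrounded by a closed one.

The next four lemmas concern a regular sequence. Gluing along fixed lines is the method of [17], and the graph of macroscopic clusters comes from [10].

**Lemma 3.1.** *Fix $\lambda\in\Lambda$, $M$ and $\epsilon>0$. For all large $n,m$, every macroscopic $\lambda$-open walk of $\omega_n$ in $B(M)$ has a shadow in $\omega_m$: a $\lambda$-open walk within uniform distance $O(\epsilon)$, up to parametrization. Closed walks have closed shadows.*

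*Proof.* By (R2), choose vertical lines with rational spacing $w<\epsilon$ such that open paths of width at most $2w$ have diameter below $\epsilon$. Let $t_i$ be the successive times at which the walk reaches a line different from the last one visited. Let $s_i$ be its last visit to the previous line before $t_i$.

The piece $[s_i,t_i]$ crosses a strip. The piece $[s_i,t_{i+1}]$ lies in a double strip and has both ends on its boundary.

Choose $\rho\ll\rho'\ll w$ so that (R1) holds on these lines for the radii $(2\rho',w/4)$ and $(4\rho,\rho'/8)$. A piece whose ends are $\rho'$ apart crosses a rectangle of height $O(\epsilon)$ between two boundary segments of length $\rho$. These quads can be chosen from a finite family. By item 5, $\omega_m$ has an open path near the rectangle whose ends are within $3\rho$ of those of the piece.

By (R1), the paths corresponding to pieces with a common end are joined locally. If the ends of $[s_i,t_{i+1}]$ are closer than $\rho'$, then (R1) directly joins the paths for $[s_i,t_i]$ and $[s_{i+1},t_{i+1}]$. Concatenate these connections, cyclically for a closed walk. ∎

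**Lemma 3.2.** *Let $\lambda\in\Lambda$ be negative.*

(a) *Every subsequential Hausdorff limit $K$ of macroscopic $\lambda$-clusters is the limit of an eventually unique sequence of clusters $K_n$. Their hull areas converge. Inclusion between clusters at different levels, and the property of being the cluster of an island, are eventually constant.*

(b) *Let $h_n(K,K')\in(\lambda,\infty]$ be the lowest level of a site adjacent to both $K_n$ and $K'_n$. Then $h_n(K,K')$ converges. Distinct pairs have distinct finite limits.*

*Proof.* (a) By (R2), $K$ crosses rational vertical lines. By (R1), two distinct macroscopic clusters cannot approach the same point of such a line. This gives uniqueness and determines inclusions.

Shadows of a walk exhausting the cluster give clusters along the whole sequence, all of whose limits contain $K$. Shadowing in the reverse direction gives equality. Shadows of circuits show that surrounding a given point outside $K$ is eventually constant. Since $K$ has zero area by (R2), the hull areas converge. Applied to a point of another limit cluster on a rational line, the same observation determines which clusters surround which.

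(b) Suppose $\liminf h_n<\lambda'\in\Lambda$. Along a subsequence, take a $\lambda'$-open path of diameter $\epsilon$ through the common neighbor, containing macroscopic pieces of both clusters. Its shadows and (R1) join $K_m$ to $K'_m$, for all large $m$, by a $\lambda'$-open path of diameter $O(\epsilon)$.

In (S), all retained gray sites are important at a scale independent of $\epsilon$. For small $\epsilon$, (R3) leaves exactly one of them. Thus $\limsup h_n\le\lambda'$.

By (R3), a gray site cannot touch three macroscopic clusters. Distinct pairs therefore use distinct important sites, whose levels are separated. ∎

Every gray site $y$ on a line is important up to a fixed fraction of its distances from the two ends. Indeed, (P) applies to the set taken before $y$ and the rest of the line, and (R5) bounds the levels of the open arms. If the line ends at the first taken site of a $\lambda$-cluster, that cluster may be added to its end. With (R3) and Lemma 2.3, this gives

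**(L)** A macroscopic stretch of the line of a site of $A$, in a bounded region outside the island of $0$, passes through a macroscopic entered island.

**Lemma 3.3.** *Let $K,K'$ be distinct limit clusters at a negative level $\lambda\in\Lambda$, outside the island of $0$. It is impossible that each is reached before the other along some subsequence, by lines staying in a bounded region.*

*Proof.* After leaving $K_0$, such a line has boundedly many gray sites, which are separated in space. It therefore follows a chain of macroscopic clusters joined by single gray sites. By Lemma 2.3(c), these sites have the levels $h_n$.

Pass to subsequences along which the two chains are fixed. By Lemma 3.2(b), both chains are available for all large $n$, and their $\prec$-order is eventually constant. Lemma 2.3(c) would force opposite orders along the two subsequences. ∎

**Lemma 3.4.** *Whether a limit $\lambda$-island $H$ is entered is eventually constant.*

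*Proof.* Suppose $H$ is not entered along a subsequence. By (R5), a circuit surrounding $H$ is completed in a bounded region before $H$ is touched. Choose a first such circuit $\gamma$, with highest site $z$. Its level is bounded by (R4) and (R5). Condition (R3) excludes a fork, so Lemma 2.4(a) holds.

The component $W$ of $\gamma\setminus\{z\}$ among sites lower than $z$ is exhausted before $z$. It does not surround $H$, whereas $W\cup\{z\}$ does. Hence $z$ is important at a macroscopic scale.

Let $z'$ be the highest site of a $\prec$-minimal path from $\gamma$ to $H$. It is higher than $z$. If its level is bounded, it is also important, by (P). By (R3), along a further subsequence some $\lambda'\in\Lambda$ lies between their levels.

By (S) and (R3), $W$ contains a macroscopic $\lambda$-cluster $K$. Thus $K$ is reached before $H$, and its $\lambda'$-cluster $K^+$ surrounds $H$ without meeting it. Lemma 3.1 and (R1) transfer the last property to all large $n$. In particular, a connection to $H$ would lie inside the circuit and could be transferred back.

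Suppose now that $H$ is entered along another subsequence. Its line is bounded by (R5). By Lemma 3.3, $K$ is reached first. Let $y$ be the last site above level $\lambda'$, outside the island of $0$, taken before $H$ is touched. It exists, since otherwise both $K$ and $H$ would be $\lambda'$-connected to $K_0$.

If $K^+$ was touched before $y$, it was exhausted before $y$, and $H$ is not entered. Otherwise $K^+$ and the $\lambda'$-cluster of $H$ are both adjacent to $y$ and untouched before it. Then (P) makes $y$ a macroscopic fork, contradicting (R3). ∎

*Proof of Theorem 1.3.* Distinct macroscopic islands eventually have distinct entrances, since a common entrance would be a fork. Lemmas 3.2–3.4 therefore give convergence along every regular sequence, provided no limit cluster is on the threshold defined by $\delta$ or $M$.

Enumerate the conditions (R1)–(R5). Choose $\rho_j,n_j$ so that the $j$th condition fails with probability at most $2^{-j}\eta$ for $n\ge n_j$. The indices satisfying all their applicable conditions form a regular sequence, and each index does so with probability at least $1-\eta$. As $\eta$ is arbitrary, we obtain convergence in probability. Only countably many thresholds are attained with positive probability.

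Finally, interleave two sequences of labelings that are conditionally independent given $\omega$. Their limits agree, so the limit is a function of $\omega$. ∎

## 4. Proof of Theorem 1.4

### 4.1. Gluing hulls

A finite connected set with connected complement is a $q$-hull exactly when its inner boundary is $q$-open and its outer boundary is $q$-closed. Let $\nu_q(H)$ be the probability of this event. Conditionally on it, the labels remain independent. Given the sea and its labels, the interiors of the islands are independent, with these conditional laws.

For $q'<q$, define
$$Q_{q',q}(H',H)=\mathbb P(H\text{ is a $q$-hull in which $H'$ is exposed}\mid H'\text{ is a $q'$-hull}).$$
Exposure factors through the hull at any intermediate level, so these kernels satisfy the Chapman–Kolmogorov equation.

A *seed* is either the site $0$, in which case we put $u=0$, or a hull at a given lower level that contains $0$ and has diameter in $[\kappa u,u]$. The constant $\kappa$ is fixed in Section 5. Suppose that a seed is exposed in a $q$-hull $H$. Then:

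- **(O1)** If $H\not\subset B(r)$, then $F(u,r)$ holds.
- **(O2)** Every $q$-closed circuit around the seed surrounds $H$. Every inversion around the seed yields an inversion around $H$ with the same outer circuit.

Indeed, a $q$-closed circuit avoids the cluster of $H$. This also handles an inversion whose outer circuit is not $q$-open. A $q$-open outer circuit cannot lie in $H$, by exposure, so it surrounds a closed circuit in $\partial H$. This proves (O2), which implies (O1).

**Lemma 4.1.** *Let $q<1/2\le q_+$ and $4r\le R\le C\min(\ell(q),\ell(q_+))$. Consider the event that some seed has no inversion around it in $B(R)$ and is $q_+$-connected to distance $R$, while its $q$-cluster is empty or lies in $B(r)$. Its probability is at most*
$$C(q_+-q)\sum_{v\le2r\ \mathrm{dyadic}}v^{3/4}\pi(u,v/4).$$

*Proof.* Either the seed is itself a gray site, or (S) gives a gray site $z$ adjacent to its cluster that is $c\max(|z|,\kappa u)$-important. If $|z|\asymp v\ge4u$, then $F(u,v/4)$ also holds. This event is independent of the label of $z$ and of its arms to distance $cv$. Apply item 4 and sum over $z$. The sites with $|z|<4u$ contribute $O((q_+-q)u^{3/4})$. ∎

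Let $q=1/2-\varepsilon$ and $s=\ell(q)$. In the next two definitions, the four *directions* are obtained by turning the picture through right angles.

A $q$-hull $H\ni0$ is *inner*, with parameters $(K,c_0)$, if $H\subset B(Ks)$ and the following holds in some direction, with $w=K^{-40}s$. The hull meets $\{x_1\ge w\}$. Moreover, given $H$, with probability at least $c_0$ there is a $(q+\varepsilon/2)$-open path from the top of
$$[0.7w,0.8w]\times[-2Ks,2Ks]\tag{3}$$
to $H$ within this rectangle.

A $q$-hull is *outer*, with parameters $(\rho,K,c_0)$, if $B(\rho s)\subset H\subset B(Ks)$ and the following holds in each direction. Given $H$, with probability at least $c_0$ there is a $(q-\varepsilon)$-closed horizontal crossing of
$$[-2Ks,-\rho s/4]\times[-\rho s/4,\rho s/4].\tag{4}$$

**Lemma 4.2.** *Given $\eta>0$, choose $K$ large and then $c_0$ small. If $K^{-40}s\ge100(u+1)$, there is an event $\Omega$ determined in $B(2Ks)$, with*
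$$\mathbb P(\Omega)\le\frac\eta K\sum_{j\ge0}2^{-0.72j}\pi(u,2^{-j}s),$$
*outside which the following holds. Every seed that is $1/2$-connected to distance $2Ks$, and has no inversion around it in $B(2Ks)$, is exposed in an inner $q$-hull.*

*Proof.* There are three possible failures.

First, the $q$-cluster may stay in $B(w)$. Lemma 4.1, with $R=s$, bounds this probability by $CK^{-1.2}$ times the displayed sum.

Second, the cluster may leave $B(Ks)$. This has probability at most $Ce^{-cK}\pi(u,s)$.

Otherwise the seed is exposed in a hull $H$ of the required size, which may fail to be inner. Let $E$ be the event of Lemma 2.2 for all four rectangles (3). Let $E_H$ be the corresponding event for a path from the top of the appropriate rectangle to $H$. Then $E\subset E_H$, and $E_H$ depends only on labels outside $H$.

Take $c_0=\theta/2$, with $\theta$ as in (2). If $H$ is not inner, then $\mathbb P(E_H\mid H)\le1/2$. Exposure depends only on labels inside $H$. By (O1), the third failure has probability at most
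$$2\mathbb P(F(u,w/4)\cap E^c)=2\pi(u,w/4)\mathbb P(E^c).$$
Choose $J$ to make $\mathbb P(E^c)$ sufficiently small. ∎

Similarly, for fixed $\rho,K$ and uniformly in $s\ge100/\rho$,
$$\sum\{\nu_q(H):B(\rho s)\subset H\subset B(Ks),\ H\text{ not outer}\}\longrightarrow0\quad\text{as }c_0\to0.\tag{5}$$
To see this, let $E$ be the closed version of the event in Lemma 2.2 for the rectangles (4). For $c_0\le\theta/2$, the sum is at most $2\mathbb E[N;E^c]$, where $N$ counts the hulls of the stated size. By RSW and the BK inequality, $\mathbb EN^2$ is bounded.

Call a family of events $G(U)$ *hereditary* if $G(U)$ depends only on labels outside $U$ and increases with $U$.

**Lemma 4.3.** *Given $\eta>0$, there are $K,c_0,C$ such that, with $\rho=1$ and $s\ge100$, every hereditary family satisfies*
$$\mathbb P(G(B(s)))\le C\sum_{H\ \mathrm{outer}}\nu_q(H)\mathbb P(G(H)\mid H)+\eta\sum_{j\ge1}2^{-j}\mathbb P(G(B(2^js))).$$

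*Proof.* Apply Lemma 2.2 at level $q-\varepsilon$ to circuits in $\mathrm{Ann}(s,2s)$. Its failure contributes an arbitrarily small multiple of $\mathbb P(G(B(2s)))$.

On success, choose the circuit using only the partition into gray, lower and higher sites. Let $U$ be the circuit with its interior. Given the partition, $G(U)$ is independent of the labels on the circuit. By (2), at the cost of a factor $\theta$ we may require the circuit to be $q$-open. Its $q$-hull $H$ then contains $B(s)$, and $G(H)$ holds.

Hulls of radius between $2^{j-1}s$ and $2^js$ contribute at most $Ce^{-c2^j}\mathbb P(G(B(2^js)))$. Choose $K$ large to discard those leaving $B(Ks)$. Then use (5) to discard the remaining hulls that are not outer. ∎

**Lemma 4.4.** *Let $H'$ be an inner $q'$-hull at scale $s$, with size parameter $K$. Let $H$ be an outer $q$-hull at scale $S$, with $\rho S\ge100Ks$. Then*
$$Q_{q',q}(H',H)\ge c(s/S)^{0.7}\nu_q(H),$$
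*where $c$ depends only on the two sets of parameters.*

*Proof.* The two hull events are independent; condition on both. Put $q''=1/2-2(1/2-q)$. This is at least the level used in the definition of an inner $q'$-hull. Use the direction supplied by $H'$, and divide the plane at $x_1=0.65w$.

In the right half-plane, replace labels outside $H$ by fresh uniform ones. Away from $H'$, each site is $q''$-open with probability at least $q''$. By FKG and RSW, the path in (3) can be glued to a half-plane arm leaving a box containing $H$. Since $1/3<0.35$, with probability at least $c(s/S)^{0.35}$ we obtain a $q''$-open path from $H'$ to the inner boundary of $H$.

In the left half-plane, replace labels in $H'$ by fresh ones. Glue a closed vertical crossing of $[0.5w,0.6w]\times[-2Ks,2Ks]$, a half-plane arm and the crossing of (4). With probability at least $c(s/S)^{0.35}$, this gives a $q''$-closed path from $\partial H'$ to the complement of $H$.

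The two events are independent. Up to level $q''$, the closed path prevents circuits in $H$ around $H'$. From that level on, every such circuit meets the open path. Thus $H'$ is exposed in $H$. ∎

### 4.2. Quasi-multiplicativity

Fix $n$. Let $G(U)$ be the event that $B(n)$ contains no inversion and no $1/2$-closed circuit around $U$. Put
$$\Xi=\sup_{0<s\le S,\ S\ge1}\pi(s)\pi(S,n)(s/S)^{0.7}\le1.$$

Given $s\le S$, apply Lemma 4.2 at scale $s'=s/(100K)$. It gives $\pi(s)\le I+\mathbb P(\Omega)$, where $I$ is the probability that $0$ is exposed in an inner hull. Moreover,
$$\mathbb P(\Omega)\pi(S,n)(s/S)^{0.7}\le\frac{\eta\,\Xi}{K}\sum_{j\ge0}2^{-0.72j}(100K2^j)^{0.7}\le\Xi/4$$
for small $\eta$.

Next apply Lemma 4.3 at scale $S$, and call its sum over outer hulls $O$. Since $I\le\pi(K^{-40}s'/4)$, its error term contributes at most $\Xi/4$ when its parameter $\eta$ is small enough. By Lemma 4.4 and (O2),
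$$\pi(n)\ge c(s/S)^{0.7}IO.$$

For the bounded values of $s$ not covered by Lemma 4.2, use one fixed inner hull in which $0$ is exposed with positive probability. Increase $S$ to a fixed constant if necessary. These choices precede the choice of parameters in Lemma 4.3, so the same estimate holds.

We conclude that $\Xi\le C\pi(n)+\Xi/2$. Taking $s=S$ gives $\pi(s)\pi(s,n)\le C\pi(n)$. The reverse inequality follows from independence.

A critical open arm and a critical closed arm together imply $F(m,n)$, and $F(m,n)$ implies an open arm. Hence
$$c(m/n)^{1/4}\le\pi(n)/\pi(m)\quad(1\le m\le n),\qquad \pi(n)\le n^{-5/48+o(1)}.\tag{6}$$
For the seed $0$, the bound in Lemma 4.1 now becomes
$$C(q_+-q)r^{3/4}\pi(r).\tag{7}$$

### 4.3. Upper bound

**Lemma 4.5.** *For fixed $M$, the variables $|A\cap B(Mn)|/b_n$ are tight. Each of the following counts, divided by $b_n$, tends to $0$ in probability as $n\to\infty$ and then $\delta\to0$:*

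(a) *the sites of $A\cap B(\delta n)$;*

(b) *for fixed $\lambda<0$, the sites of $A\cap B(Mn)$ whose $p_n(\lambda)$-cluster is empty or has diameter less than $\delta n$.*

*Proof.* By Lemma 2.3, a site $x\in A$ has no inversion around it in $B(x,|x|/2)$, and its line leaves that box. Away from the origin, (1) bounds the levels on the line. Both (b) and tightness there follow from (6) and (7).

For dyadic $s\le\delta n$, let $s'=s^2/n$. By (1), with probability tending to $1$ as $\delta\to0$, the sites taken outside each $B(s)$ have labels at most $1/2+(s')^{-3/4}$. On this event, (7) bounds the expected contribution of $\mathrm{Ann}(2s,4s)$ by
$$Cs^2\pi(s')\le C(s/n)^{3/2}b_n.$$
Sum over $s$, using the trivial bound when $s\le C\sqrt n$. ∎

We also need a second moment estimate. For a box of side $s$, let $Z$ count its sites $x$ satisfying $F(x;u,s/32)$. Use disjoint boxes around the two sites of a pair and apply (6). This gives $\mathbb E(\pi(u)Z)^2\le Cs^4\pi(s)^2$. Summing over dyadic $s\le\rho n$, and over boxes covering $B(Mn)$ with bounded overlap, we get
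$$\mathbb E\sum(\pi(u)Z)^2\le C\rho^{3/2}b_n^2.\tag{8}$$

### 4.4. Lower bound

Work at level $p=p_n(-1)$. By (L), for suitable $\delta,M$ there is, with probability close to $1$, an entered island $H\subset B(Mn)$ of diameter at least $\delta n$.

For small $\rho$, with probability close to $1$, every such hull contains a box of radius $2\rho n$. Indeed, its cluster contains one of the successive extremal crossings of one of boundedly many rectangles. The number of these crossings is tight by BK. Given one of them, RSW on its unexplored side gives a positive chance of attaching a small circuit at each of arbitrarily many scales.

By (5) and Markov's inequality, $H$ is outer with respect to at least $cn^2$ centers, with probability at least $1/2$. This event is determined by the sea and its labels. By Lemmas 4.2 and 4.4, each such center is exposed in $H$ with conditional probability at least $c\pi(n)$. The second moment bound gives constants $c_1,c_2>0$ such that, with probability at least $c_1$, the island $H$ has at least $c_2b_n$ exposed sites.

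Impose (R4) and (R5), at a cost of at most $c_1/4$. We discard three kinds of exposed sites $x$.

First, discard $x$ if, for some dyadic $v\ge s_0$, there is a $cv$-fork as in Lemma 2.1(c) within distance $Cv$ of $x$. The expected number discarded is at most
$$Cn^2\sum_{v\ge s_0}v^{-3/4}\frac{\pi(n)}{\pi(v)}\le Cs_0^{-1/2}b_n.$$

Second, for a fixed $q<1/2$, discard $x$ if its $q$-cluster has diameter below $s_0$. By (7) and quasi-multiplicativity, this costs at most $C(1/2-q)s_0^{3/4}b_n$.

Third, discard $x$ if that diameter exceeds $s_1$. This costs at most $Cs_1^{1/4}e^{-cs_1/\ell(q)}b_n$.

Choose $s_0$, then $q$, then $s_1$, to make these losses small. By Corollary 2.5, the $q$-hull of each remaining site contains a site of $A$. It has at most $Cs_1^2$ sites. Thus, with probability at least $c$, the process invades at least $cb_n$ sites outside the island of $0$ before leaving $B(M'n)$.

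For small $\zeta$, the following event $E_n$ therefore has probability bounded below. Some $p_n(-1)$-cluster in $\mathrm{Ann}(\zeta n,M'n)$ surrounds $0$, and the process started from its hull invades at least $cb_n$ sites before leaving $B(M'n)$.

On $E_n$, the process started from $0$ invades the same sites. The event depends only on the annulus and its boundary. Its versions at the scales $(\zeta/2M')^jn$ are thus independent, and with high probability one of the first few occurs. By (6), $b_n/\sigma_n$ is tight. Together with Lemma 4.5, this proves Theorem 1.4. ∎

## 5. Proofs of Theorems 1.1 and 1.2

We compare the number of invaded sites with an area that has a scaling limit. Let $p'<p<1/2$, $\ell'=\ell(p')$ and $\ell=\ell(p)$. For a $p'$-hull $H'$, put
$$m(H')=\max_{y\in\partial H'}\mathbb E\big[|T(H',y)|\mid H'\big].$$
Choose a maximizer $y^*$ in a way that commutes with translations.

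Let $\chi$ be a translation-invariant function of $p'$-hulls with values in $[0,1]$. We require that it equal $1$ for diameters in $[\ell',C_0\ell']$ and vanish for diameters outside $[\kappa u,u]$, where $u=\ell'/\sqrt\kappa$. Here $C_0$ is a large constant and $\kappa$ a small one. For a $p$-hull $H$, define
$$W(H)=\sum_{H'\text{ exposed in }H}m(H'),\qquad Y(H)=\pi(\ell')\sum_{H'\text{ exposed in }H}\chi(H')|H'|.$$

**Lemma 5.1.** *Given $\delta,\eta>0$, if $\ell'$ and $\ell/\ell'$ are large enough, there is $\beta\in[0,C]$ such that*
$$\mathbb E\sum_H\big|\mathbb E[W(H)-\beta Y(H)\mid H]\big|\le\eta R^2\pi(\ell)\qquad(R\ge\ell).$$
*The sum is over $p$-islands in $B(R)$ of diameter greater than $2\delta\ell$. The constant $C$ does not depend on $\delta$ or $\eta$.*

*Proof.* We may take $\delta$ small. Let $G(U)$ be the event that $U$ is surrounded neither by a $p$-closed circuit in $B(\delta\ell)$ nor by an inversion with a $p$-open outer circuit. This family is hereditary. Set
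$$\Phi_q(H)=\mathbb P(G(H)\mid H\text{ is a $q$-hull}).$$
By (O2), $\Phi_{q'}=Q_{q',q}\Phi_q$ for $q'<q\le p$. If $H\not\subset B(\delta\ell)$, then $\Phi_p(H)$ is the conditional probability that $H$ is an island.

For $r\le\delta\ell/4$,
$$\mathbb P(G(B(r)))\asymp\pi(\ell)/\pi(r),\tag{9}$$
with constants depending on $\delta$. The upper bound follows from $G(B(r))\subset F(r,\delta\ell)$ and holds for all $r$. For the lower bound, Lemma 4.2 exposes $0$ in an inner $p$-hull with probability at least $c\pi(\ell)$. By RSW and item 3, that hull is an island with conditional probability at least $c$. The independent events $F(0,r)$ and $G(B(r))$ then both occur.

On hulls containing $0$, define the signed measure
$$d_{p'}(H')=\nu_{p'}(H')\big\{\mathbb P(0\in T(H',y^*)\mid H')-\beta\pi(\ell')\chi(H')\big\},$$
and put $d_q=d_{p'}Q_{p',q}$. Choose $\beta$ so that $\sum d_{p'}\Phi_{p'}=0$.

By (9), the two measures being compared each have $\Phi$-mass at most $C\pi(\ell)$ before multiplication by $\beta$. By Lemma 4.3, the second has $\Phi$-mass at least $c\pi(\ell)$. For this last bound it suffices to use one fixed value $\delta_0\ge\delta$, which also fixes $C_0$. Thus $\beta\le C(\delta)$.

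The quantity
$$V(q)=\sum_H|d_q(H)|\Phi_q(H)$$
is nonincreasing and at most $C(\delta)\pi(\ell)$. Suppose that $V(q)\ge\eta\pi(\ell)$ at a level whose scale $s=\ell(q)$ is separated from $\ell'$ and $\ell$ by sufficiently large constant factors. The positive and negative parts of $d_q$ then each have $\Phi$-mass at least $\eta\pi(\ell)/2$.

Apply Lemma 4.2, with parameter $\eta'$, to the seed $0$ for the positive part and to hull seeds for the negative part. Distinct hull seeds give disjoint events, since only the outermost can be exposed. The event $\Omega$ is independent of $G(B(2Ks))$. By (6) and (9), hulls that are not inner carry $\Phi$-mass at most $C(\delta)\eta'\pi(\ell)$. Choose $\eta'$ to make this at most $\eta\pi(\ell)/4$.

On inner hulls, $\Phi_q\le C\pi(\ell)/\pi(s)$. Both parts of $d_q$ therefore give mass at least $c\pi(s)$ to inner hulls.

Now move to the level $q^+$ with scale $100Ks$. By Lemma 4.4, the images of both parts dominate $c\pi(s)\nu_{q^+}$ on outer hulls. By Lemma 4.3 and (9), this common measure has $\Phi$-mass at least $c\pi(\ell)$. It cancels, so
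$$V(q^+)\le V(q)-c(\delta,\eta)\pi(\ell).$$
Only boundedly many such steps are possible. Hence $V(p)\le\eta\pi(\ell)$ once $\ell/\ell'$ is large. Summing over translates proves the stated estimate, after adjusting $\eta$.

Finally, the function $\Phi$ for $\delta_0$ is at most the one for $\delta$. Testing $d_p$ against it gives $c\beta\le C+\eta$, with universal constants. ∎

Fix $\lambda'<\lambda<0$ in $\Lambda$, and take $p'=p_n(\lambda')$ and $p=p_n(\lambda)$. Let $H_1,\dots,H_N$ be the list in Theorem 1.3 at level $\lambda$.

**Lemma 5.2.** *For fixed $\delta',M$, sum over entered $p'$-islands $H'\subset B(Mn)$ of diameter at least $\delta'n$, with entrances $y$. Then*
$$\mathbb E\sum_{H'}\Big(m(H')-\mathbb E\big[|T(H',y)|\mid H',y\big]\Big)=o(b_n).$$

*Proof.* The summands are nonnegative. It suffices to show that $\sum|T(H',y^*)\setminus T(H',y)|=o(b_n)$ in probability, since the second moment bound gives uniform integrability. Every site $x$ counted here is exposed in $H'$.

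Discard the sites within distance $2\zeta n$ of $y$ or $y^*$. The number of islands is tight, so (8) makes their contribution negligible as $\zeta\to0$.

Given $\rho\ll\zeta$, choose $\lambda''<\lambda'$ so that, with high probability, all $p_n(\lambda'')$-clusters in the region have diameter at most $\rho n$. Let $C_x$ be the cluster of $x$ at this level. By (7), we may also discard $x$ if $\operatorname{diam}C_x<\delta''n$, for small enough $\delta''$.

Consider the lines from $y$ and from $y^*$ to $C_x$. If they meet before reaching $C_x$, then Lemma 2.3(c) shows that their continuations coincide. Both invasions thus reach $C_x$ through the same entrance and explore it in the same order. There are no macroscopic forks, with high probability. By Corollary 2.5, $x\in T(H',y^*)$ would then imply $x\in T(H',y)$.

The two lines must therefore provide disjoint open crossings of $\mathrm{Ann}(x;\rho n,\zeta n)$. Also, $F(x;0,\rho n)$ holds. By item 2, for some $\xi>1/4$ the expected number of such sites is at most
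$$C\rho^{-1/4}(\rho/\zeta)^\xi b_n.$$
Let $\rho\to0$ and then $\zeta\to0$. ∎

From now on take $\chi(H')=\chi_0(|\lambda'|^{4/3}\operatorname{diam}H'/n)$, with $\chi_0$ a fixed continuous cutoff satisfying the requirements above. For a function $f$ on the plane, let $f(H)$ be its value at a canonically chosen point of $H/n$.

**Lemma 5.3.** *Fix $M,\eta>0$ and finitely many bounded continuous functions $f$. Choose $\lambda$ sufficiently negative, then $\delta$ sufficiently small, then $\lambda'$ sufficiently negative. There are deterministic $\beta_n\in[0,C]$ such that, for large $n$, with probability at least $1-\eta$:*

(a) *the islands $H_i$ have diameter at most $\eta n$, and each contains at most $\eta b_n$ sites of $A$;*

(b) *at most $\eta b_n$ sites of $A\cap B(Mn)$ lie outside these islands;*

(c) *for each $f$ and every $j\le N$,*
$$\Big|\sum_{i\le j}f(H_i)\big(|A\cap H_i|-\beta_nY(H_i)\big)\Big|\le\eta b_n.$$

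*Proof.* Choose $\lambda$ so that, with high probability, all $p$-islands meeting $B(Mn)$ have diameter at most $\rho n$. Restrict the sums to islands of at most this size. For small $\rho$, parts (a) and (b) follow from (8) and Lemma 4.5.

At either level, the entered islands and their entrances are determined by the sea and its labels. So is their order, except when entrances coincide, which has vanishing probability for macroscopic islands. Given the sea, the contributions of different islands are independent.

By (O1) and (8), the expected sum of their conditional variances is at most $C\rho^{3/2}b_n^2$. This applies to $|T(H',y)|$ and $Y(H)$, and to $W(H)$ by Jensen's inequality. Kolmogorov's inequality thus lets us replace any of these variables by its conditional mean, uniformly in the partial sums.

By Lemma 4.5, we may restrict $A\cap H_i$ to $p'$-islands of diameter at least $\delta'n$, with $\delta'$ chosen last. By Corollary 2.5 and Lemma 2.1, with high probability the entered ones are exactly those exposed in $H_i$, and each contributes $|T(H',y)|$.

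Concentration and Lemma 5.2 replace these contributions by $m(H')$. By (7), restoring the smaller $p'$-islands has negligible cost. We have now replaced $|A\cap H_i|$ by $W(H_i)$. Concentration at level $p$ and Lemma 5.1 replace it by $\beta_nY(H_i)$. The bound on $\beta_n$ is universal, so $\rho$ can indeed be chosen first. ∎

*Proof of Theorem 1.1.* We first use $b_n$ in place of $a_n$. Fix a time horizon. By Theorem 1.4 and (6), for large $M$ the rescaled process stays in $B(M/2)$ up to that time, with high probability.

Apply Lemma 5.3, also taking $\delta$ small enough for (L). At every time, the rescaled invaded set is then close to the union of $\{0\}$ and the islands $H_i/n$ already entered. These islands are explored one after another.

The sum defining $Y(H_i)$ runs, with high probability, over the entered $p'$-islands in $H_i$. By Theorem 1.3,
$$\frac{Y(H_i)}{\pi(\ell')n^2}\longrightarrow y_i$$
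in probability, where $y_i$ is a function of $\omega$. Put $\beta'_n=\beta_n\pi(\ell')/\pi(n)$, a bounded sequence.

Consider the process that visits the limit islands in order and deposits mass $\beta'_ny_i$ in the $i$th at unit speed. By Lemma 5.3, it approximates our measures uniformly in time. It also approximates our sets, up to a small change of time. The errors can be made arbitrarily small.

Given any subsequence, choose a further one along which $\beta'_n$ converges for each of a sequence of improving approximations and increasing horizons. Along it, the measures converge in probability. The sets converge at the continuity times of an increasing limit process. The limit is a function of $\omega$.

For two such subsequences, the approximating processes differ only by a deterministic linear change of time. By Theorem 1.4, its factor stays bounded away from $0$ and $\infty$ as the approximation improves. Hence any two subsequential limits also differ by such a time change.

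To remove this factor, let
$$S_n=\sum_k(1-\|v_k\|_2/n)_+,$$
and define $a_n$ by $\mathbb E\min(1,S_n/a_n)=1/2$. By (R5) and Theorem 1.4, along the subsequences above $S_n/b_n$ converges to an almost surely positive and finite variable. Thus $a_n\asymp b_n$, and all limits agree under this normalization.

The limit measure $\mu_t$ has mass $t$. It has no atoms, by (8) and Lemma 4.5(a). At most countably many times are discontinuities of $X$ with positive probability. The self-similarity proved next rules out any such time $t>0$. ∎

*Proof of Theorem 1.2.* Interleaving two sequences shows that the limiting law does not depend on the sequence $n\to\infty$.

Compare the scales $n$ and $rn$. By (6), $a_{rn}/a_n$ is bounded above and below. Any limit point $h$ makes the limit process invariant in law when time is multiplied by $h$, mass is divided by $h$ and space is divided by $r$. Our normalization determines $h$ uniquely.

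The resulting function $h(r)$ is multiplicative and locally bounded, so $h(r)=r^D$. Since $a_n\asymp n^2\pi(n)$, the bounds (6) give $7/4\le D\le91/48$.

Finally, the law of $\omega$ is invariant under rotations [9]. We may therefore couple a rotated copy of the lattice to the same $\omega$ and interleave the two sequences. None of the arguments above depends on the orientation of the lattice, and neither does the law of $S_n$. The two limits coincide. ∎
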